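\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\Fb}{{\mathbb F}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Rok}{h^{\rm Rok}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{Sofic measure entropy and the size of generating partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the bound on sofic measure entropy which comes from the Kolmogorov-Sinai theorem is not sharp, so that sofic entropy and Rokhlin entropy are distinct invariants. Given a nonabelian free group of finite rank and $0<h<\infty$, we construct a free mixing action which has entropy $h$ with respect to every sofic approximation sequence but has no generating partition of finite Shannon entropy. We also give an algebraic example with $h=0$, for which the value $-\infty$ is not excluded.
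\end{abstract}

\maketitle

\section{Introduction}

By the Kolmogorov-Sinai theorem, the entropy of a measure-preserving transformation can be computed on any generating partition, and in particular it is no larger than the Shannon entropy of such a partition. Rokhlin showed that for an aperiodic ergodic transformation this bound is optimal: the entropy is the infimum of the Shannon entropies of the countable generating partitions \cite{Roh67}. The same sharp form of the theorem holds for free ergodic actions of countably infinite amenable groups \cite{SewTuc16}.

Bowen extended entropy to those actions of a sofic group $G$ which have a generating partition of finite Shannon entropy \cite{Bow10}, and Kerr and Li removed this hypothesis \cite{KerLi11}. Kerr then described the resulting invariant by means of finite partitions and proved a Kolmogorov-Sinai theorem, which says that it can be computed within any generating $\sigma$-algebra \cite{Ker13}. For every ergodic action and every sofic approximation sequence $\Sigma$, Theorem~2.6 and Lemma~4.1 of that paper give
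\[
h_{\Sigma,\mu}(X,G)\leq \Rok(X,G):=\inf\{H(\alpha):\alpha\text{ is a countable generating partition}\}.
\]
The right side is the Rokhlin entropy, which Seward showed to govern the size of finite generators \cite{Sew19}. Equality holds for Bernoulli actions and for Gibbs measures with strong spatial mixing \cite{Alp17,AusPod18}. It fails for a trivial reason when the action has no finite models over $\Sigma$, as the left side is then $-\infty$. Whether this is the only way it can fail for a free ergodic action has been a basic open problem in the subject \cite{Sew16,Bow18}.

In this note we show that the sharp form of the theorem is false, by an infinite margin and for all $\Sigma$ at once. Let $G$ be a nonabelian free group of finite rank. We prove in Theorem~\ref{T-main} that for every $0<h<\infty$ there is a free mixing action with
\[
h_{\Sigma,\mu}(X,G)=h\quad\text{for every }\Sigma,\qquad\qquad \Rok(X,G)=\infty .
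\]
Thus the generator-free definition is needed even for actions of finite entropy. The example is a product of finite-state processes whose sofic entropies tend to zero while their Rokhlin entropies tend to infinity. These processes also show that Rokhlin entropy is not additive under direct products and does not obey the subgroup formula (Theorem~\ref{T-product}), which settles further problems from \cite{Sew16}. At the endpoint $h=0$ we obtain a free mixing algebraic action of infinite Rokhlin entropy whose sofic entropy is at most zero for every $\Sigma$ and equal to zero for some (Theorem~\ref{T-algebraic}).

Our processes, defined in Section~\ref{S-chains}, are error-correcting codes on a tree, and are relatives of the shifts studied by Austin, Bowen, and Shriver \cite{ABS24}. We twist the parity checks by the Frobenius automorphism. This limits the number of redundant checks on every finite graph and lets us compute the sofic entropy exactly in Section~\ref{S-sofic}. The lower bound in Section~\ref{S-Rokhlin} uses Bowen's functional $F$ and its monotonicity under splitting \cite{Bow10a}. The new step is to stop splitting a generator when it has revealed half of the code symbol, at which moment $F$ must be large. This is an entropic version of the barrier between iterative and optimal decoding \cite{MMU08}, which is known to disappear in the presence of a height function \cite{KRU11}. The contrast between an action and its height extensions also underlies the recent construction of a group without fixed price \cite{OAI26}. That work prompted our approach, although we do not use its results.

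We do not know whether the value $-\infty$ occurs in Theorem~\ref{T-algebraic}, or whether every nonamenable sofic group has actions like ours. We also leave open whether a measure-preserving action can have two different nonnegative sofic entropies, as a topological action can \cite{ABL22}.

\section{Definitions and a family of Markov chains}\label{S-chains}

Throughout, $G$ is a free group with a finite basis $S$ containing two distinct elements $a$ and $b$. Its Cayley tree has an edge from $g$ to $gs$ for $g\in G$ and $s\in S$, and $B_n$ is the ball of radius $n$ about $e$. Logarithms are to base $2$, and $[r]=\{1,\dots,r\}$.

Every sofic approximation sequence for $G$ is asymptotically equal to a sequence of homomorphisms, so we take $\Sigma=\{\sigma_i:G\to\Sym(d_i)\}$ to be of this form. We view $V=[d_i]$ as a right $G$-set via $vg=\sigma_{i,g^{-1}}(v)$. For each $n$, the map $g\mapsto vg$ is injective on $B_n$ for all but $o(d_i)$ points $v$.

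Let $A$ be an inverse limit of finite sets $A_n$, with projections $\pi_n$. Let $G$ act on $A^G$ by $(gx)_{g'}=x_{g^{-1}g'}$, preserving a probability measure $\mu$. The \emph{name} of a labelling $x\in A^V$ at $v$ is $(x_{vg})_{g\in G}$, and $P_x$ is the average over $v$ of the point masses at these names. Write $\Omega(\cO,\sigma_i)=\{x\in A^V:P_x\in\cO\}$. We use the Kolmogorov-Sinai theorem in the following standard form (see \cite{Ker13,Aus16,Bow18}), where $\cO$ ranges over the weak$^*$ neighbourhoods of $\mu$:
\begin{equation}\label{E-entropy}
h_{\Sigma,\mu}(A^G,G)=\sup_n\inf_{\cO}\limsup_{i\to\infty}\frac1{d_i}\log|\pi_n(\Omega(\cO,\sigma_i))| .
\end{equation}
Each $P_x$ is invariant. Hence if $\mu$ is ergodic and $x_i$ are random labellings with $\Eb P_{x_i}\to\mu$, then $P_{x_i}\to\mu$ in probability.

Let $k\geq10^5$ be an integer and let $K$ be the field with $q=2^k$ elements. The following lemma is a variant of an argument of Zyablov and Pinsker \cite{ZP81}.

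\begin{lemma}\label{L-matrix}
For all sufficiently large $r$ there is an invertible $r\times r$ matrix $U$ over $K$ with the following properties, where $L=rk$.
\begin{enumerate}
\item[(i)] For $x\neq0$ the vector $(U^{\mathsf T}x,x)$ has at least $r/2$ nonzero coordinates.
\item[(ii)] Let $\ell_1,\dots,\ell_{2r}:K\to[k+1]$ satisfy $\sum_{\zeta\in K}2^{-\ell_j(\zeta)}\leq1$. Then for every integer $J$, at most $2^{(J-L)_++2r}$ of the vectors $z=(x,Ux)$ satisfy $\sum_j\ell_j(z_j)=J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $U$ uniformly among all matrices. It is invertible with probability at least $1/4$. A given nonzero vector has the form $(U^{\mathsf T}x,x)$ with probability at most $2^{-L}$, and at most $2^{2r+L/2}$ vectors have fewer than $r/2$ nonzero coordinates. Thus (i) fails with probability at most $2^{2r-L/2}$.

Given $(\ell_j)$ and $J$, at most $2^J$ vectors $z\in K^{2r}$ satisfy $\sum_j\ell_j(z_j)=J$. Partition them, independently of $U$, into at most $2^{(J-L)_++r}$ nonempty blocks of size at most $2^{L-r}$. As $(\ell_j)$ and $J$ vary we obtain at most $(k+1)^{2rq}q^{2r}\leq2^{Mr}$ blocks, where the integer $M$ depends only on $k$. Any $n$ linearly independent vectors lie in $C=\{(x,Ux):x\in K^r\}$ with probability at most $2^{-Ln}$. So the probability that some block contains $M+1$ linearly independent elements of $C$ is at most $2^{Mr}2^{-r(M+1)}=2^{-r}$. If there is no such block then every block contains at most $q^M$ elements of $C$, and $q^M\leq2^r$ for large $r$.
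\end{proof}

For each $k$ fix such an $r\geq(k+1)^2$ and such a $U$. We suppress the dependence on $k$ from the notation. Define an additive automorphism $\theta$ of $K^r$ by
\[
\theta(x)(j)=((Ux)(j))^2 .
\]
The $2r$ elements $x(j)$ and $\theta(x)(j)$ are the \emph{ports} of $x$. If $x$ is uniformly distributed then its ports are uniform and, by (i), pairwise independent.

We also need a noise distribution of small bias, as in \cite{NN93}. For a probability measure $\eta$ on $K$ write $\hat\eta(\zeta)=\sum_{\zeta'}\eta(\zeta')(-1)^{\Tr(\zeta\zeta')}$, where $\Tr:K\to\Fb_2$ is the trace. Let $\eta_0$ be the empirical distribution of $2^{17}k$ independent uniform points. By Hoeffding's inequality, with probability at least $1-2^{k+1}e^{-k}>0$ we have $|\hat\eta_0(\zeta)|\leq2^{-8}$ for all $\zeta\neq0$. Fix such an $\eta_0$, and let $\eta$ be the mixture of $\eta_0*\eta_0$ and the uniform measure with weights $1-1/k$ and $1/k$. Then $\eta$ has full support, and
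\begin{equation}\label{E-noise}
0\leq\hat\eta(\zeta)\leq2^{-16}\ \text{ for }\zeta\neq0,\qquad H(\eta)\leq36+2\log k .
\end{equation}

\begin{definition}\label{D-network}
A \emph{network} is a countable set $\cN$ of nodes together with a permutation $\tau$ of $\cN\times[r]$. If $\tau(c,j)=(c',j')$, we regard $(c,j)$ as an edge from $c$ to $c'$, and for $y\in(K^r)^\cN$ we set
\[
(Ty)_c(j)=\theta(y_{c'})(j'),\qquad Ny=y+Ty .
\]
Suppose that the network is a forest. Call a finite set $D$ of nodes \emph{convex} if its intersection with each component is connected or empty, and write $E(D)$ for the set of edges with both ends in $D$. The \emph{chain} on $\cN$ is the probability measure on $(K^r)^\cN$ whose marginal on each convex set $D$ is
\[
\mu_D(y)=q^{-r|D|}\prod_{(c,j)\in E(D)}q\,\eta((Ny)_c(j)).
\]
\end{definition}

The $2r$ half-edges at a node use its $2r$ ports. Since ports are uniform, summing over leaves shows that the marginals are consistent. Since they are pairwise independent, the restrictions of the chain to two convex sets at distance at least $2$ are independent, as one sees by summing over an interior node of each connecting path.

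We next spread a network thinly over a right $G$-set $V$.

\begin{definition}\label{D-cells}
Let $m\in\{0,1\}^V$, and call $v$ \emph{marked} if $m_v=1$. If $v$ is marked and $va^i$ is unmarked for $0<|i|<r$, then $\{v,va,\dots,va^{r-1}\}$ is a \emph{cell}, in which $va^{j-1}$ has \emph{position} $j$. Distinct cells are disjoint. A vertex in no cell is \emph{idle}. A \emph{wire} is a path $v,vb,\dots,vb^n$ with $n\geq1$ whose ends lie in cells and whose inner vertices are idle.

The network $\cN(m)$ has the cells as its nodes, with $\tau(c,j)=(c',j')$ if a wire runs from position $j$ of $c$ to position $j'$ of $c'$. Given $y\in(K^r)^{\cN(m)}$, put $\xi_v=y_c$ if $v\in c$, put $\xi_v=y_c(j)$ if $v$ is an inner vertex of the wire $(c,j)$, and put $\xi_v=0\in K$ otherwise. Write $x(m,y)$ for the labelling $(m_v,\xi_v)_{v\in V}$, with alphabet $\{0,1\}\times(K^r\sqcup K)$.
\end{definition}

The map $\tau$ is a permutation whenever $V$ is finite. Now take $V=G$, and mark the vertices independently with probability $\rho=1/(r\sqrt k)$. A vertex lies in a cell with probability
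\[
\delta=r\rho(1-\rho)^{2r-2}\in\big[\tfrac12k^{-1/2},k^{-1/2}\big],
\]
and these events are independent along each coset of $\langle b\rangle$. So almost surely every vertex lies on a wire and $\cN(m)$ is a network. It is a forest, being obtained from a subforest of the Cayley tree by contraction. Let $y$ be distributed according to the chain on $\cN(m)$. We write $(X_k,\mu_k)$ for the shift action of $G$ with the law of $x(m,y)$.

Set $z_v=\xi_v(j)$ and $z'_v=\theta(\xi_v)(j)$ if $v$ has position $j$, and $z_v=z'_v=\xi_v$ if $v$ is idle. Given $m$, the family $(\xi_g)$ is a Markov chain indexed by the Cayley tree. Its one-point marginals are uniform, and its only interactions are the following: $\xi_g=\xi_{ga}$ if $g$ and $ga$ lie in the same cell; $z_g=z'_{gb}$ if $gb$ is idle; and the edge from $g$ to $gb$ has weight $\eta(z_g+z'_{gb})$ if $gb$ lies in a cell.

\begin{lemma}\label{L-mixing}
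The action $G\curvearrowright(X_k,\mu_k)$ is free and mixing.
\end{lemma}

\begin{proof}
It is free because the marks form a nontrivial Bernoulli factor. Let $Q$ be a finite subtree and consider the geodesic joining $Q$ to a distant translate $gQ$. Given $m$, the restrictions of $\xi$ to $Q$ and $gQ$ are independent if the geodesic contains an edge without interaction. They are also independent if it enters and leaves a cell along $b$-edges, since it then uses two different ports. One of these always happens unless the geodesic is labelled $a^ib^na^j$ with $|i|,|j|<r$, and in that case the second happens with probability at least $1-(1-\delta)^{|n|-1}$. As the conditional law of $\xi$ on $Q$ depends only on the marks within distance $2r$ of $Q$, mixing follows.
\end{proof}

\section{Computation of sofic entropy}\label{S-sofic}

We first consider an arbitrary finite network $\cN$. For $u,y\in(K^r)^\cN$ put $\langle u,y\rangle=(-1)^{\Tr\sum_{c,j}u_c(j)y_c(j)}$, and let $T^*$ and $N^*$ be the adjoints for this pairing. Since $\Tr(\zeta^2)=\Tr(\zeta)$,
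\[
(T^*u)_c=U^{\mathsf T}\bar u_c,\qquad\text{where }\bar u_{c'}(j')=u_c(j)^{1/2}\text{ when }\tau(c,j)=(c',j').
\]
We regard $u$ as a function on the edges and its support as a subgraph. We need two facts.
\begin{enumerate}
\item[(A)] If a node $c$ meets the support of $u$ and $(N^*u)_c=0$, then at least $r/2$ half-edges at $c$ lie in the support.
\item[(B)] At most $2^n$ elements of $\ker N^*$ are supported on a given set of $n$ edges.
\end{enumerate}
The first is Lemma~\ref{L-matrix}(i). The second follows from the classical observation that fixed vectors $u_i$ of the semilinear map $T^*$ which are independent over $\Fb_2$ are independent over $K$. Indeed, take a shortest relation $\sum\zeta_iu_i=0$, normalized so that one coefficient is $1$. Applying $T^*$ and subtracting gives $\zeta_i=\zeta_i^{1/2}$, and so $\zeta_i\in\Fb_2$ for all $i$.

Write $\eta(y)=\prod_{c,j}\eta(y_c(j))$ and $\hat\eta(u)=\prod_{c,j}\hat\eta(u_c(j))$. Fourier inversion gives
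\begin{equation}\label{E-Fourier}
\sum_y\eta(Ny)\langle w,y\rangle=\sum_{u:\,N^*u=w}\hat\eta(u).
\end{equation}
Let $Z\geq1$ be the value of this sum for $w=0$. Then $\nu(y)=\eta(Ny)/Z$ is a probability measure on $(K^r)^\cN$, and $\pi(u)=\hat\eta(u)/Z$ is a probability measure on $\ker N^*$.

Let $D$ be a nonempty set of nodes outside of which $w$ vanishes. A solution of $N^*u=w$ is \emph{rooted at} $D$ if every component of its support meets $D$. We write $Q(u)$ for the union of $D$ and the set of nodes which meet the support. The next estimate is a Peierls bound.

\begin{lemma}\label{L-Peierls}
For every integer $R\geq0$, the sum of $\hat\eta(u)$ over the solutions rooted at $D$ with $|Q(u)|>R$ is at most $2^{4r|D|-R}$.
\end{lemma}

\begin{proof}
Consider the solutions with $|Q(u)|=n$. Explore the support starting from $D$, recording at each node which of its $2r$ half-edges belong to it. This shows that there are at most $2^{2rn}$ supports. Each has at most $rn$ edges, and so carries at most $2^{rn}$ solutions by (B). By (A) each has at least $r(n-|D|)/4$ edges, so that $\hat\eta(u)\leq2^{-4r(n-|D|)}$ by \eqref{E-noise}. The total is at most $2^{4r|D|-rn}$. Now sum over $n>R$.
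\end{proof}

\begin{lemma}\label{L-local}
Let $n_R$ be the number of nodes whose $R$-neighbourhood does not span a tree.
\begin{enumerate}
\item[(i)] $\log Z\leq2^{4r+1}(2^{-R}|\cN|+n_R)$.
\item[(ii)] Suppose that $R\geq|D|$ and that the $R$-neighbourhood of $D$ spans a forest in which $D$ is convex. Then every Fourier coefficient of the marginal of $\nu$ on $D$ is within $(|D|+1)2^{4r|D|-R}$ of the corresponding coefficient of $\mu_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eps_c$ be the sum of $\hat\eta(u)$ over the nonzero $u\in\ker N^*$ rooted at $\{c\}$. By Lemma~\ref{L-Peierls} we have $\eps_c\leq2^{4r}$. By (A) the support of such a $u$ has no leaves, so $\eps_c\leq2^{4r-R}$ if the $R$-neighbourhood of $c$ spans a tree. Decomposing elements of $\ker N^*$ into components gives $Z\leq\prod_c(1+\eps_c)$, which proves (i). It also shows that the $\pi$-probability that the support meets $c$ is at most $\eps_c$.

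Let $w$ vanish outside $D$. Each solution of $N^*u=w$ is uniquely the sum of a solution $u'$ rooted at $D$ and an element $u''\in\ker N^*$ whose support avoids $Q(u')$. Thus by \eqref{E-Fourier}
\[
\int\langle w,y\rangle\,d\nu(y)=\sum_{u'\text{ rooted}}\hat\eta(u')\,\pi\{u'':u''\text{ avoids }Q(u')\}.
\]
The terms with $|Q(u')|>R$ contribute at most $2^{4r|D|-R}$. In any other term the support of $u'$ lies in the given forest and has all its leaves in $D$, and so is contained in $E(D)$. These terms therefore sum to
\[
\pi\{u'':u''\text{ avoids }D\}\sum_{N^*u'=w,\ \operatorname{supp}u'\subseteq E(D)}\hat\eta(u').
\]
The first factor is at least $1-|D|2^{4r-R}$. The second equals $\int\langle w,y\rangle\,d\mu_D(y)$ by Fourier inversion. This proves (ii).
\end{proof}

Fix a set $I$ of integers $k\geq10^5$. Let $(W,\omega)$ be the product of the actions $X_k$ for $k\in I$ and a Bernoulli action whose base is finite and has entropy $h_0\geq0$. It is mixing by Lemma~\ref{L-mixing}.

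Given $\sigma_i$ we define a \emph{random labelling} of $V$ for $W$, choosing the factors independently. For the Bernoulli factor we use independent labels. For $X_k$ we mark the vertices independently with probability $\rho$, choose $y$ according to the measure $\nu$ of the network $\cN(m)$, and take $x(m,y)$. Set
\[
h_k=H(\rho,1-\rho)+\delta H(\eta).
\]

\begin{theorem}\label{T-sofic}
For every $\Sigma$ the random labellings satisfy $P_x\to\omega$ in probability, and $h_{\Sigma,\omega}(W,G)=h_0+\sum_{k\in I}h_k$.
\end{theorem}

\begin{proof}
Consider one factor $X_k$, a finite subtree $Q$, and $\eps>0$. Choose $n$ so that $Q\subseteq B_n$ and, with probability at least $1-\eps$, every wire meeting $Q$ lies in $B_n$. The labels on $Q$ are then determined by the marks and by the restriction of $y$ to the convex set $D$ of cells which meet $B_n$. Choose $R$ so that Lemma~\ref{L-local}(ii) gives an error less than $\eps$ in total variation whenever $|D|\leq|B_n|$. Then choose $n'$ so that, with probability at least $1-\eps$, all cells and wires which meet the $R$-neighbourhood of $D$ lie in $B_{n'}$.

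If $g\mapsto vg$ is injective on $B_{n'+2r}$, we can couple the marks near $v$ with those near $e$. The law of $(x_{vg})_{g\in Q}$ is then within $3\eps$ of the marginal of $\mu_k$. This holds for all but $o(d_i)$ points $v$. Since the factors are chosen independently we get $\Eb P_x\to\omega$, and the first assertion follows by ergodicity.

Returning to one factor, the labelling $x=x(m,y)$ occurs with probability
\[
\rho^{|m|}(1-\rho)^{d_i-|m|}\,Z^{-1}\prod_{v:\ vb\text{ in a cell}}\eta(z_v+z'_{vb}),
\]
where $|m|$ is the number of marks and $Z$ is computed in $\cN(m)$. Suppose that $P_x$ is close to $\mu_k$ and $i$ is large. Then for any given $R$, all but a small proportion of the cells have an $R$-neighbourhood which is contained in a bounded tree-like ball of $V$. Thus $d_i^{-1}\log Z$ is small by Lemma~\ref{L-local}(i). The logarithm of the remaining factors is $d_i$ times the $P_x$-integral of a continuous function whose $\mu_k$-integral is $-h_k$. So for every $\eps>0$ there is a neighbourhood $\cO$ of $\mu_k$ such that, for large $i$, every labelling of the form $x(m,y)$ in $\Omega(\cO,\sigma_i)$ has probability between $2^{-d_i(h_k+\eps)}$ and $2^{-d_i(h_k-\eps)}$.

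In particular there are at most $2^{d_i(h_k+\eps)}$ such labellings. Now let $x$ be an arbitrary labelling with $P_x$ close to $\mu_k$. Read off $m$ from $x$, and read off $y$ from the first vertices of the cells, using $0$ where the label is not in $K^r$. The copying rules of Definition~\ref{D-cells} hold $\mu_k$-almost surely, and with probability close to $1$ they involve only a bounded ball. Hence $x$ agrees with $x(m,y)$ outside a small proportion of $V$, and $P_{x(m,y)}$ is also close to $\mu_k$. It follows that $|\Omega(\cO',\sigma_i)|\leq2^{d_i(h_k+2\eps)}$ for a smaller neighbourhood $\cO'$ and large $i$.

The corresponding estimates for the Bernoulli factor are immediate. Apply \eqref{E-entropy} with $\pi_n$ the projection onto the first $n$ factors. The bounds on cardinality give the upper bound for the entropy. The lower bound follows from the upper bounds on probability, since the random labelling lies in any given $\Omega(\cO,\sigma_i)$ with probability tending to $1$.
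\end{proof}

\section{Comparison with Rokhlin entropy}\label{S-Rokhlin}

For the moment let $G\curvearrowright(W,\omega)$ be any measure-preserving action and let $\cW$ be an invariant $\sigma$-algebra. All partitions are countable and have finite entropy, and we identify random variables with the partitions they induce. Write $(g\xi)(w)=\xi(g^{-1}w)$ and $\xi^Q=\bigvee_{g\in Q}g\xi$. The relative form of Bowen's functional \cite{Bow10a} is
\[
F(\beta|\cW)=H(\beta|\cW)-\sum_{s\in S}I(\beta;s\beta|\cW),
\]
where $I$ is mutual information. It is continuous in the metric $H(\beta|\beta')+H(\beta'|\beta)$. For a $\sigma$-algebra $\cC$ put
\[
\Phi_s(\xi|\cC)=H(\xi\vee s\xi|\cC\vee s\cC)-2H(\xi|\cC)\leq0,\qquad \Phi(\xi|\cC)=H(\xi|\cC)+\sum_{s\in S}\Phi_s(\xi|\cC).
\]
The chain rule gives
\begin{equation}\label{E-add}
F(\beta\vee\xi|\cW)=F(\beta|\cW)+\Phi(\xi|\beta\vee\cW).
\end{equation}
If $z$ and $z'$ are measurable with respect to $\xi\vee\cC$, it also gives
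\begin{equation}\label{E-ports}
\Phi_s(\xi|\cC)\leq H(z,sz'|\cC\vee s\cC)-H(z|\cC)-H(z'|\cC).
\end{equation}

Call $\beta'$ a \emph{splitting} of $\beta$ if $\beta\leq\beta'\leq\beta\vee s\beta\vee\cW$ for some $s\in S\cup S^{-1}$. Say that a finite partition $\xi$ is \emph{Markov over} $\cW$ if for every finite subtree $Q$, writing $Q_s=\{g\in Q:gs\in Q\}$,
\[
H(\xi^Q|\cW)=|Q|H(\xi|\cW)-\sum_{s\in S}|Q_s|\,I(\xi;s\xi|\cW).
\]
This holds when $(g\xi)_{g\in G}$ is a tree-indexed Markov chain conditionally on $\cW$. The next lemma is essentially due to Bowen \cite{Bow10a,Bow10b}.

\begin{lemma}\label{L-F}
(i) If $\beta'$ is a splitting of $\beta$ then $F(\beta'|\cW)\leq F(\beta|\cW)$.

(ii) Let $\xi$ be Markov over $\cW$, and let $\gamma\geq\xi$ be measurable with respect to $\cW$ and the translates of $\xi$. Then $F(\gamma|\cW)\geq F(\xi|\cW)$.
\end{lemma}

\begin{proof}
For (i), put $\cC=\beta\vee\cW$. If $s\in S$ is the generator which, up to inversion, is used in the splitting, then one of $\beta'$ and $s\beta'$ is measurable with respect to $\cC\vee s\cC$. So $\Phi_s(\beta'|\cC)\leq-H(\beta'|\cC)$, and \eqref{E-add} applies.

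For (ii), suppose that a finite nonempty set $P\subseteq G$ is closed under deleting the first letter of a reduced word. Then $\sum_s|P\cap sP|=|P|-1$, and so $\sum_s|P\cup sP|-(2|S|-1)|P|=1$. For $n\geq1$ this applies to $B_n$ and to each $(B_n)_{s'}$. Since $(B_n\cup sB_n)_{s'}=(B_n)_{s'}\cup s(B_n)_{s'}$, we obtain $F(\xi^{B_n}|\cW)=F(\xi|\cW)$.

By continuity we may assume that $\gamma\leq\xi^{B_n}\vee\cW$ for some $n$. Adjoining the partitions $g\xi$ for $g\in B_n$ in order of increasing word length is a sequence of splittings of $\gamma$. Hence $F(\gamma|\cW)\geq F(\xi^{B_n}|\cW)$.
\end{proof}

Let $\alpha$ be a generating partition. Let $\gamma_0$ be trivial, $\gamma_1=\alpha$, and $\gamma_{n+1}=\gamma_n\vee s_n\gamma_n$ for $n\geq1$, where $s_n$ runs cyclically through $S\cup S^{-1}$. Call $\beta$ \emph{intermediate} if $\gamma_n\leq\beta\leq\gamma_{n+1}$ for some $n$. Since $F(\beta|\cW)\leq H(\beta)$, Lemma~\ref{L-F}(i) shows that
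\begin{equation}\label{E-intermediate}
F(\beta|\cW)\leq H(\alpha)\quad\text{for every intermediate }\beta .
\end{equation}
The partitions $\gamma_n$ increase to the full $\sigma$-algebra, and we can pass from $\gamma_n$ to $\gamma_{n+1}$ through intermediate partitions by adjoining one atom at a time.

Let $z$ be a $K$-valued random variable with conditional law $P(\cdot|\cC)$. Define the $\cC$-measurable function
\[
\ell(\zeta)=\big\lceil-\log\big(\tfrac12P(\zeta|\cC)+\tfrac1{2q}\big)\big\rceil\in[k+1],
\]
and call the random variable $\lambda=\ell(z)$ the \emph{length} of $z$ given $\cC$. Then $\sum_\zeta2^{-\ell(\zeta)}\leq1$ and $H(z|\cC)\leq\Eb\lambda\leq H(z|\cC)+2$.

\begin{lemma}\label{L-edge}
Let $\lambda$ be the length of $z$ given $\cC$, and $\lambda'$ the length of $z'$ given $\cC'$. Then
\[
H(z,z'|\cC\vee\cC')-H(z|\cC)-H(z'|\cC')\leq5+H(z+z'|\cC\vee\cC')-\Eb\max(\lambda,\lambda').
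\]
\end{lemma}

\begin{proof}
Let $P$ be the conditional law of $z+z'$ given $\cC\vee\cC'$. The weights $\frac12(2^{-\ell(\zeta)}+2^{-\ell'(\zeta')})P(\zeta+\zeta')$ have sum at most $1$. By Gibbs' inequality,
\[
H(z,z'|\cC\vee\cC')\leq1+\Eb\min(\lambda,\lambda')+H(z+z'|\cC\vee\cC').
\]
Now use $H(z|\cC)+H(z'|\cC')\geq\Eb\lambda+\Eb\lambda'-4$.
\end{proof}

Let $(W_1,\omega_1)$ be a probability space, and give $W_1\times[r]$ the product $\bar\omega$ of $\omega_1$ and counting measure. Call a measure-preserving bijection $\tau$ of $W_1\times[r]$ \emph{expanding} if
\[
\bar\omega\big(\bar B\cap\tau^{-1}\bar B\big)\leq r\,\omega_1(B)^2+\sqrt r
\]
for all measurable $B\subseteq W_1$, where $\bar B=B\times[r]$. The following estimate is the source of the gap between the two entropies.

\begin{lemma}\label{L-halfway}
Let $\tau$ be expanding, let $\xi:W_1\to K^r$ be measurable, and let $\cC$ be a $\sigma$-algebra for which $\bar h=H(\xi|\cC)$ satisfies $L/2-r\leq\bar h\leq L/2$. Let $\lambda(\cdot,j)$ and $\lambda'(\cdot,j)$ be the lengths of $\xi(j)$ and $\theta(\xi)(j)$ given $\cC$. Then
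\[
M:=\int\max(\lambda,\lambda'\circ\tau)\,d\bar\omega\geq\bar h+\tfrac3{20}L-5r .
\]
\end{lemma}

\begin{proof}
Put $J=\sum_j(\lambda(\cdot,j)+\lambda'(\cdot,j))$, $B=\{J>L\}$, $p=\omega_1(B)$, and $\Delta=\Eb(J-L)_+$, so that $\Eb(1_BJ)=\Delta+Lp$. Given $\cC$ and $J$, Lemma~\ref{L-matrix}(ii) leaves at most $2^{(J-L)_++2r}$ possibilities for $\xi$. Also $J$ takes at most $2r(k+1)\leq2^r$ values. Therefore
\[
\bar h\leq\Delta+3r .
\]
Since $J\leq2L+2r$ we have $\Delta\leq Lp+2r$, and so $p\geq1/2-6/k\geq1/5$.

If $p\geq4/5$ then, using $\bar h\leq L/2$,
\[
M\geq\tfrac12\Eb J\geq\tfrac12(\bar h-3r)+\tfrac25L\geq\bar h+\tfrac3{20}L-\tfrac32r .
\]
If $p\leq4/5$ we instead integrate the pointwise inequality
\[
\max(\lambda,\lambda'\circ\tau)\geq1_{\bar B}\lambda+(1_{\bar B}\lambda')\circ\tau-(k+1)1_{\bar B\cap\tau^{-1}\bar B}.
\]
As $r\geq(k+1)^2$, this yields
\[
M\geq\Delta+Lp-(k+1)(rp^2+\sqrt r)\geq\bar h+Lp(1-p)-5r,
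\]
and here $p(1-p)\geq4/25>3/20$.
\end{proof}

We now return to the product action $(W,\omega)$ of Section~\ref{S-sofic} and fix $k\in I$. Cells and wires will refer to the factor $X_k$. Let $W_1$ be the event that $e$ has position $1$. Put $\kappa=\omega(W_1)=\delta/r$, and let $\omega_1$ be the normalized restriction of $\omega$ to $W_1$. The map $(w,j)\mapsto a^{1-j}w$ identifies $W_1\times[r]$ with the event that $e$ lies in a cell. Let $\tau$ be the first return map of $b^{-1}$ to this event. It moves from the start of a wire to its end.

\begin{lemma}\label{L-expanding}
The map $\tau$ is expanding.
\end{lemma}

\begin{proof}
Choose a homomorphism $\sigma:G\to\Sym(d)$ uniformly at random, together with independent marks. Condition on $\sigma_a$ and the marks. This fixes the cells, say $n$ in number. The first return map of a uniform permutation to a fixed subset is uniform, so the network is given by a uniform permutation of its $rn$ pairs $(c,j)$. For a fixed set of $pn$ cells, the number of wires with both ends in the set is hypergeometric with mean $rp^2n$. By Hoeffding's inequality it exceeds $(rp^2+\sqrt r)n$ with probability at most $e^{-2n}$. Since there are $2^n$ sets, with probability tending to $1$ as $d\to\infty$ no set of cells exceeds this bound.

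Random homomorphisms are asymptotically free in probability. Hence there is a sofic approximation sequence along which the marks yield a network with this property with probability at least $1/2$. By Theorem~\ref{T-sofic} we can choose labellings $x_i$ with such networks for which $P_{x_i}\to\omega$.

Given a clopen set $B\subseteq W_1$, apply the bound to the cells whose first vertex has its name in $B$. Count only the wires of length at most $R$, let $i\to\infty$, and then let $R\to\infty$. This gives the required inequality for $B$. The general case follows by approximation.
\end{proof}

\begin{lemma}\label{L-lower}
$\Rok(W,G)\geq\sqrt k/20$.
\end{lemma}

\begin{proof}
Let $\cW$ be generated by the marks of $X_k$ and by all the other factors of $W$. Write $\xi,z,z'$ for $\xi_e,z_e,z'_e$. Then $\xi$ is Markov over $\cW$, and its translates together with $\cW$ generate the full $\sigma$-algebra. We have
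\begin{gather*}
H(\xi|\cW)=\delta L+(1-\delta)k,\qquad I(\xi;a\xi|\cW)=\delta L-\delta k,\\
I(\xi;b\xi|\cW)=k-\delta H(\eta),
\end{gather*}
and the other mutual informations vanish. So $F(\xi|\cW)=\delta H(\eta)$, and by Lemma~\ref{L-F}(ii) we have $F(\gamma|\cW)\geq0$ for every $\gamma\geq\xi$.

Let $\alpha$ be a generating partition of finite entropy. For intermediate $\beta$ consider
\[
\bar h=H_{\omega_1}(\xi|\beta\vee a\beta\vee\dots\vee a^{r-1}\beta\vee\cW).
\]
This equals $L$ for $\beta=\gamma_0$ and tends to $0$ along the $\gamma_n$. It is continuous along increasing limits, and it drops by at most $r$ when one set is adjoined to $\beta$. We can therefore fix an intermediate $\beta$ for which $L/2-r\leq\bar h\leq L/2$.

Let $\beta^*$ be the partition which records $g\beta$ for every $g$ in the cell of $e$, and records $\beta$ if $e$ is idle. Modulo $\cW$ it is obtained from $\beta$ by splittings. Namely, $r-1$ times adjoin the $a$-translate of the current partition on the event that $e$ and $a$ share a cell, and then do the same with $a^{-1}$. Put $\cC=\beta^*\vee\cW$. By \eqref{E-intermediate}, Lemma~\ref{L-F}(i), and \eqref{E-add},
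\begin{equation}\label{E-gap}
H(\alpha)\geq F(\beta^*|\cW)=F(\beta^*\vee\xi|\cW)-\Phi(\xi|\cC)\geq-\Phi(\xi|\cC).
\end{equation}

It remains to estimate $\Phi(\xi|\cC)$. Let $\lambda$ and $\lambda'$ be the lengths of $z$ and $z'$ given $\cC$. They agree on the event $W_0$ that $e$ is idle. Neither $\xi$ nor the information in $\cC$ changes when we move within a cell. Hence each of the $r$ positions contributes $\kappa\bar h$ to $H(\xi|\cC)$, and off $W_0$ the functions $\lambda$ and $\lambda'$ are those of Lemma~\ref{L-halfway}. Thus
\[
H(\xi|\cC)\leq r\kappa\bar h+\Eb(1_{W_0}\lambda),\qquad \Phi_a(\xi|\cC)\leq-(r-1)\kappa\bar h,
\]
the second inequality because $a\xi=\xi$ whenever $e$ and $a$ share a cell. Since $H(z+bz'|\cW)=\delta H(\eta)$, inequality \eqref{E-ports} and Lemma~\ref{L-edge} give
\[
\Phi_b(\xi|\cC)\leq5+\delta H(\eta)-\Eb\max(\lambda,b\lambda').
\]
Along a wire with vertices numbered $0,\dots,n$ we have $\lambda_i=\lambda_i'$ for $0<i<n$, and so
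\[
\sum_{0\leq i<n}\max(\lambda_i,\lambda'_{i+1})-\sum_{0<i<n}\lambda_i\geq\max(\lambda_0,\lambda_n').
\]
Integrating over the Kakutani tower of $\tau$ gives $\Eb\max(\lambda,b\lambda')-\Eb(1_{W_0}\lambda)\geq\kappa M$, with $M$ as in Lemma~\ref{L-halfway}. That lemma applies by Lemma~\ref{L-expanding}, and we obtain
\[
\Phi(\xi|\cC)\leq5+\delta H(\eta)+\kappa(\bar h-M)\leq5-\delta\big(\tfrac3{20}k-5-H(\eta)\big).
\]
By \eqref{E-noise} and $k\geq10^5$ the last bracket is at least $0.14k$. As $\delta\geq\frac12k^{-1/2}$, we get $\Phi(\xi|\cC)\leq5-0.07\sqrt k\leq-\sqrt k/20$. The result now follows from \eqref{E-gap}.
\end{proof}

\begin{theorem}\label{T-main}
Let $G$ be a nonabelian free group of finite rank and let $0<h<\infty$. Then there is a free mixing action $G\curvearrowright(W,\omega)$ such that $h_{\Sigma,\omega}(W,G)=h$ for every sofic approximation sequence $\Sigma$ and $\Rok(W,G)=\infty$.
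\end{theorem}

\begin{proof}
Put $\eps_k=h_k+H(\delta,1-\delta)$. By \eqref{E-noise} we have $\eps_k\to0$ as $k\to\infty$. Choose an infinite set $I$ with $\sum_{k\in I}\eps_k<h$, and take $h_0=h-\sum_{k\in I}h_k$. Now apply Lemma~\ref{L-mixing}, Theorem~\ref{T-sofic}, and Lemma~\ref{L-lower}, the last for every $k\in I$.
\end{proof}

Taking $I=\{k\}$ and $h_0=0$ gives examples with a finite generating partition: the sofic entropy of $X_k$ is $h_k\to0$ for every $\Sigma$, while $\Rok(X_k,G)\geq\sqrt k/20$.

Write $\hat G$ for the profinite completion of $G$, with Haar measure and the translation action, which is free and ergodic.

\begin{theorem}\label{T-product}
(i) The action $W$ of Theorem~\ref{T-main} satisfies $\Rok(W\times\hat G,G)<\infty$, although $\Rok(W,G)=\infty$ and $\Rok(\hat G,G)=0$.

(ii) For large $k$ there is a subgroup $G'\leq G$ of finite index such that
\[
\Rok(X_k,G')<[G:G']\,\Rok(X_k,G)<\infty .
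\]
\end{theorem}

\begin{proof}
Let $\chi:G\to\Zb$ be the exponent sum of $b$. Let $\alpha_k$ be the partition of $X_k$ which records $m_e$ and $z_e+z'_b$, so that $H(\alpha_k)\leq\eps_k$. The function $\chi$ is constant on each cell. Hence, given all translates of $\alpha_k$, the labels on $\chi^{-1}(n+1)$ determine those on $\chi^{-1}(n)$.

It follows that $\xi_e\vee\bigvee_{0\leq i<M}b^i\alpha_k$ is generating for $G'=\chi^{-1}(M\Zb)$. Its entropy is at most $H(\xi_e)+M\eps_k$. Together with Lemma~\ref{L-lower} this gives (ii), on taking first $k$ and then $M$ large.

The action on $\hat G$ is generated by a rapidly decreasing sequence of open normal subgroups, so it has Rokhlin entropy zero. The reduction of $\chi$ modulo $M$ extends continuously to $\hat G$. For $k\in I$, let $\beta_k$ be the partition of $W\times\hat G$ which records whether this extension vanishes for $M=M_k$ and, if it does, records the variable $\xi_e$ of $X_k$. We can choose the $M_k$ so that $\sum_kH(\beta_k)<\infty$. The partitions $\alpha_k$ and $\beta_k$, together with finite entropy generators for $\hat G$ and the Bernoulli factor, then form a generating partition of finite entropy.
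\end{proof}

\section{Algebraic actions}\label{S-algebraic}

Here we treat the endpoint $h=0$. For each $k\geq10^5$ we now take the integer $r$ of Section~\ref{S-chains} to be the rank of a subgroup $\Gamma\leq G$ of finite index, which is possible because these ranks are unbounded. By Schreier's formula $r>[G:\Gamma]$. Fix a basis $s_1,\dots,s_r$ of $\Gamma$, and make every right $G$-set into a network by $\tau(v,j)=(vs_j,j)$. For $G$ itself this is a forest whose components are the cosets $g\Gamma$. Extend $\theta$ and $T$ coefficientwise to power series and set
\[
Y_k=\{y\in(K[[t]]^r)^G:y=(1+t)Ty\},\qquad Y=\prod_{k\geq10^5}Y_k .
\]
Then $G$ acts by automorphisms on the compact abelian group $Y$, preserving the Haar measure $\omega$.

Each component of the forest has an integer-valued height function which increases by one along every edge. The defining equation expresses the values at one height as a bijective function of the values at the next. So restricting to one height in each component identifies $Y_k$ with a full product of copies of $K[[t]]^r$, and likewise modulo $t^n$. Reduction modulo $t^n$ therefore carries Haar measure to Haar measure on the group of solutions modulo $t^n$. The latter measure is the chain of Definition~\ref{D-network} with $K$, $\theta$, and $\eta$ replaced by $K[t]/(t^n)$, $(1+t)\theta$, and the point mass at $0$. The ports are still pairwise independent.

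\begin{lemma}\label{L-gap}
The action on $Y$ is free and mixing, and for each $k$ the map $(w,j)\mapsto(s_j^{-1}w,j)$ on $Y\times[r]$ is expanding.
\end{lemma}

\begin{proof}
Let $\varphi$ be a real function of mean zero which depends on finitely many coordinates of finitely many factors modulo some $t^n$. By the remarks after Definition~\ref{D-network}, $\langle g\varphi,\varphi\rangle=0$ for all but finitely many $g$. Such functions are dense among the real functions of mean zero, so the action is mixing. It is free because $G$ is torsion-free.

Let $\Lambda=\sum_j(s_j+s_j^{-1})$. Then $\langle\Lambda^{2n}\varphi,\varphi\rangle$ is a fixed linear combination of numbers of walks of length $2n$ between given vertices of the $2r$-regular tree. Each of these is at most $(2\sqrt{2r-1})^{2n}$ \cite{Kes59}. By the spectral theorem $\Lambda$ has norm at most $2\sqrt{2r-1}$ on the functions of mean zero. Applying this to $1_B-\omega(B)$ gives $\sum_j\omega(B\cap s_jB)\leq r\omega(B)^2+\sqrt r$.
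\end{proof}

Call $\Sigma$ \emph{cofinal} if it consists of the actions on $G/G_i$, where the $G_i$ are normal subgroups of finite index and every subgroup of finite index contains $G_i$ for all large $i$.

\begin{lemma}\label{L-zero}
We have $h_{\Sigma,\omega}(Y,G)\leq0$ for every $\Sigma$, with equality if $\Sigma$ is cofinal.
\end{lemma}

\begin{proof}
Fix $k$ and a finite $G$-set $V$ with $d$ elements. View $P=1+(1+t)T$ as an $Ld\times Ld$ matrix over $\Fb_2[t]$. Its determinant has degree at most $Ld$, and is nonzero because it takes the value $1$ at $t=1$. So the Smith normal form of $P$ over $\Fb_2[[t]]$ has diagonal entries $t^{n_j}$ with $\sum_jn_j\leq Ld$. Let $n'>n$. Only the indices with $n_j>n'-n$ contribute to the image modulo $t^n$ of the kernel of $P$ modulo $t^{n'}$. This image therefore has dimension at most $nLd/(n'-n)$ over $\Fb_2$.

If $\cO$ is a small enough neighbourhood of $\omega$, then for every labelling in $\Omega(\cO,\sigma_i)$ the component $y$ of index $k$ satisfies $Py\equiv0$ modulo $t^{n'}$ outside a small proportion of $V$. Thus, for any given $\eps>0$, we can arrange that $Py$ takes at most $2^{\eps d}$ values modulo $t^{n'}$. There are then at most $2^{\eps d+nLd/(n'-n)}$ possibilities for $y$ modulo $t^n$. Apply this to finitely many $k$ at a time, and let $\eps\to0$ and $n'\to\infty$. By \eqref{E-entropy} we get $h_{\Sigma,\omega}(Y,G)\leq0$.

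Now let $\Sigma$ be cofinal, and fix $k$ and $M$. For large $i$, the group $G_i$ lies in the kernel of the homomorphism $\Gamma\to\Zb/M\Zb$ which sends each $s_j$ to $1$. The network on $G/G_i$ then has a height function with values in $\Zb/M\Zb$. Choose the values of $y$ at height $0$ independently according to Haar measure, and use the equation $y=(1+t)Ty$ to define them at heights $-1,\dots,-(M-1)$.

Let $D\subseteq G$ be convex. Suppose that $vD$ misses height $0$ and that $g\mapsto vg$ is injective on the $M$-neighbourhood of $D$ in the forest. By the description of Haar measure above, $(y_{vg})_{g\in D}$ then has the law of the restriction to $D$ of a random element of $Y_k$. These conditions fail for a proportion at most $|D|/M+o(1)$ of the points $v$. Make the choices independently for different $k$, letting $M$ and the number of factors treated tend to infinity slowly with $i$. We obtain random labellings with $\Eb P_y\to\omega$. By ergodicity every $\Omega(\cO,\sigma_i)$ is nonempty for large $i$, and so the entropy is nonnegative.
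\end{proof}

\begin{theorem}\label{T-algebraic}
Let $G$ be a nonabelian free group of finite rank. The algebraic action $G\curvearrowright(Y,\omega)$ is free and mixing and has infinite Rokhlin entropy. Its sofic entropy is $0$ or $-\infty$ for every $\Sigma$, and is $0$ for every cofinal $\Sigma$.
\end{theorem}

\begin{proof}
In view of Lemmas~\ref{L-gap} and~\ref{L-zero}, only the Rokhlin entropy remains to be considered. Suppose that $\alpha_0$ is a generating partition of finite entropy, and fix $k$. The join $\alpha$ of the translates of $\alpha_0$ by a set of right coset representatives is generating for $\Gamma$, and $H(\alpha)\leq rH(\alpha_0)$.

We form $F$ and $\Phi$ for the group $\Gamma$ and its basis. Let $\cW$ be generated by the factors other than $Y_k$ and by the coordinates of $Y_k$ outside $\Gamma$. Let $\xi_n$ be the coordinate of $Y_k$ at $e$, reduced modulo $t^n$. It is Markov over $\cW$, with $F(\xi_n|\cW)=nL-r\cdot nk=0$.

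Put $z_j=\xi_n(j)$ and $z_j'=(1+t)\theta(\xi_n)(j)$, so that $z_j=s_jz_j'$. For every $\sigma$-algebra $\cC$, inequality \eqref{E-ports} gives $\Phi_{s_j}(\xi_n|\cC)\leq-H(z_j|\cC)$, and hence $\Phi(\xi_n|\cC)\leq0$. So if $\gamma$ is measurable with respect to $\cW$ and the translates of $\xi_n$, then by \eqref{E-add} and Lemma~\ref{L-F}(ii)
\[
F(\gamma|\cW)\geq F(\gamma\vee\xi_n|\cW)\geq0 .
\]
Letting $n\to\infty$ and using continuity, we get $F(\gamma|\cW)\geq0$ for every partition $\gamma$.

As in the proof of Lemma~\ref{L-lower}, choose a partition $\beta$ which is intermediate for $\alpha$ and satisfies $L/2-r\leq H(\xi_1|\beta\vee\cW)\leq L/2$. By \eqref{E-ports} and Lemmas~\ref{L-edge}, \ref{L-halfway}, and~\ref{L-gap},
\[
\Phi(\xi_1|\beta\vee\cW)\leq10r-\tfrac3{20}L\leq-L/10 .
\]
Hence, by \eqref{E-intermediate} and \eqref{E-add},
\[
rH(\alpha_0)\geq F(\beta|\cW)=F(\beta\vee\xi_1|\cW)-\Phi(\xi_1|\beta\vee\cW)\geq rk/10 .
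\]
Since $k$ is arbitrarily large, this contradicts $H(\alpha_0)<\infty$.
\end{proof}

\end{document}
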